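\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\reg}{\operatorname{reg}_{\rm even}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\title[The $1$-factorization and Hamilton decomposition conjectures]
{A short proof of the $1$-factorization and Hamilton decomposition conjectures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of three theorems of Csaba, K\"uhn, Lo, Osthus and Treglown
about graphs of large order $n$.
\begin{itemize}
\item[(i)] If $n$ is even, every regular graph of degree at least
$2\lceil n/4\rceil-1$ is $1$-factorizable.
\item[(ii)] Every regular graph of degree at least $\lfloor n/2\rfloor$ splits into
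Hamilton cycles and at most one perfect matching.
\item[(iii)] If minimum degree $\delta\ge n/2$ forces a $2r$-factor, then it forces
$r$ edge-disjoint Hamilton cycles.
\end{itemize}
All three follow from one lemma, which completes small prescribed linear forests to a
Hamilton decomposition. Its proof rests on K\"onig's theorem and on a way of recolouring
$K_{2,4}$. We use neither the regularity lemma nor the K\"uhn--Osthus decomposition
theorem for robust expanders, whose undirected case we also reprove.
\end{abstract}

\maketitle

\section{Introduction}

Csaba, K\"uhn, Lo, Osthus and Treglown~\cite{CKLOT} settled three old problems for
large graphs: the $1$-factorization conjecture, the Hamilton decomposition conjecture,
and the problem of packing Hamilton cycles under Dirac's condition. Their proof fills a
memoir, and it builds on the work of K\"uhn and Osthus on Kelly's
conjecture~\cite{KO1,KO2} and on a paper of K\"uhn, Lapinskas and Osthus~\cite{KLO}.
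Here we prove the three theorems, with the same sharp bounds, without using the results
of these papers. Apart from textbook material we quote two facts: that a robust
outexpander has one Hamilton cycle (Theorem~\ref{KOT}), and the
estimate~\eqref{regest} for regular factors.

\subsection{The $1$-factorization conjecture}
A \emph{$1$-factorization} is a partition of the edges of a graph into perfect matchings.
The following statement was conjectured, for every even $n$, by Chetwynd and
Hilton~\cite{CH}.

\begin{thm}[\cite{CKLOT}]\label{onefact}
For all sufficiently large even $n$, each $n$-vertex regular graph of degree
$D\ge2\lceil n/4\rceil-1$ has a $1$-factorization.
\end{thm}

Graphs with two odd components show that the bound cannot be lowered. Perkovic and
Reed~\cite{PR} had dealt with $D\ge(1/2+\eps)n$. Recently Chen, Folz and Shan~\cite{CFS}
proved the overfull conjecture for large graphs. This much more general result on edge
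colourings gives another route to Theorem~\ref{onefact}, though not to the theorems below.

\subsection{The Hamilton decomposition conjecture}
A \emph{Hamilton decomposition} is a partition of the edges into Hamilton cycles. The
next theorem answers a question of Nash-Williams~\cite{NW}.

\begin{thm}[\cite{CKLOT}]\label{hamdec}
For all sufficiently large $n$, each $n$-vertex regular graph of degree
$D\ge\lfloor n/2\rfloor$ is the edge-disjoint union of Hamilton cycles and at most one
perfect matching.
\end{thm}

Below this degree the graph may be disconnected. For $D\ge(1/2+\eps)n$, an approximate
version is due to Christofides, K\"uhn and Osthus~\cite{CKO} and the exact one to K\"uhn
and Osthus~\cite{KO2}. The latter has been generalized to the Oberwolfach problem by
Kang, Methuku and Oviedo~\cite{KMO}. On the way to Theorem~\ref{hamdec} we prove the
following.

\begin{thm}\label{nocut}
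Let $\nu>0$, and let $n$ be sufficiently large in terms of $\nu$. Let $G$ be an
$n$-vertex regular graph of even degree in which each vertex set $S$ sends at least
$\nu|S|(n-|S|)$ edges to its complement. Then $G$ has a Hamilton decomposition.
\end{thm}

The dense regular robust expanders of~\cite{KO2} satisfy this hypothesis, so
Theorem~\ref{nocut} contains the undirected form of the K\"uhn--Osthus theorem. (For
bipartite robust expanders see Granet~\cite{Granet}.) We do not recover the theorem for
digraphs in~\cite{KO1}.

\subsection{Packing Hamilton cycles under a minimum degree condition}
Let $\reg(n,\delta)$ be the largest even $D$ such that all $n$-vertex graphs of minimum
degree $\delta$ have a $D$-factor. For $n/2\le\delta<n$ it is
known~\cite{CKO,HMS,Kat} that $\reg(n,\delta)\ge(n-2)/4$ and
\begin{equation}\label{regest}
\reg(n,\delta)=\tfrac12\Big(\delta+\sqrt{n(2\delta-n)}\Big)+O(1).
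\end{equation}

\begin{thm}[\cite{CKLOT}]\label{packing}
For all sufficiently large $n$, each $n$-vertex graph of minimum degree $\delta\ge n/2$
has $\reg(n,\delta)/2\ge(n-2)/8$ edge-disjoint Hamilton cycles.
\end{thm}

This is optimal, as $r$ edge-disjoint Hamilton cycles form a $2r$-factor. Graphs far from
the extremal examples for Dirac's theorem were handled in~\cite{KLO}. Choi, Kang and
Kim~\cite{CKK} have since found the exact number of edge-disjoint Hamilton cycles in
every large Dirac graph. Their proof uses the results of~\cite{CKLOT} and~\cite{KO2}.

\subsection{Outline of the argument}
Everything is reduced to the `completion lemma' (Lemma~\ref{complete}). Roughly, it says
that in an expanding graph, small linear forests prescribed one for each colour extend to
a Hamilton decomposition whenever the degrees permit. The forests need not be localized
in the sense of~\cite{CKLOT}. As a result, the edges across a sparse cut can be
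distributed by an equitable edge colouring, and there is no `critical case'.

The main idea in the proof of the lemma is as follows. Suppose that two $2$-factors share
a copy of $K_{2,4}$ whose smaller class is $\{x,y\}$. Four vertices can be paired up in
three ways, and each $2$-factor rules out just one of these. Using the third, we can
recolour the copy so that $x$ and $y$ lie on a common cycle in \emph{both} $2$-factors
(Lemma~\ref{switch}). No parity obstruction arises. So in the last stage of the
decomposition we do not have to find Hamilton cycles. Arbitrary perfect matchings between
prescribed sets will do, and K\"onig's theorem provides them.

Many ingredients have earlier sources. The recolouring is a very small case of the
detachment method of Hilton~\cite{Hilton} and Nash-Williams~\cite{NW2}. The plan of
reserving an absorber with switches and then decomposing the rest approximately is that
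of~\cite{KO1}. From~\cite{CKLOT} we take the use of fictive edges, the treatment of
exceptional vertices by Hall's theorem, and the vertex splitting in
Section~\ref{sec:nocut}. Finishing with K\"onig's theorem is as in~\cite{PR}, and closing
up path covers through a reserved vertex set is as in~\cite{FLS}. The prescribed palette
theorem of~\cite{CFS} is a counterpart of the completion lemma for perfect matchings.
Further sources are named where they are used.

Section~\ref{sec:derive} splits the theorems into cases, and Section~\ref{sec:tools}
collects the tools. Graphs with and without a sparse cut are treated in
Sections~\ref{sec:cliques} and~\ref{sec:connected}. The completion lemma is proved in
Section~\ref{sec:complete}.

\section{Notation}

We write $V$ for the vertex set under consideration and $S^c$ for $V\setminus S$. Let
$e_G(S)$ be the number of edges of $G$ inside $S$, and let $e_G(S,T)$ be the number of
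pairs $(s,t)\in S\times T$ with $st\in E(G)$. Here $S$ and $T$ may overlap. Put
$d_G(v,T):=e_G(\{v\},T)$, and $f(S):=\sum_{v\in S}f(v)$ for a function $f$. When $V$ is
partitioned into two classes, each edge is either a \emph{crossing} or an \emph{inside}
edge.

Graphs are simple, except that we sometimes add \emph{fictive} edges. These count as
different from one another and from all real edges, even when they have the same ends. A
\emph{linear forest} is a graph $J$ on $V$ whose components are paths. We let $V(J)$
denote its set of non-isolated vertices, and say that these vertices \emph{lie in} $J$.
Given a partition $U,W$ of $V$, we call $J$ \emph{balanced} if
\[
\sum_{u\in U}(2-d_J(u))=\sum_{w\in W}(2-d_J(w)),
\quad\text{equivalently}\quad e_J(U)-e_J(W)=|U|-|W|.
\]
Adding or deleting crossing edges does not affect this property.

We argue asymptotically. Each graph is tacitly a member of a sequence whose order $n$
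tends to infinity, and conclusions are claimed for all sufficiently large members. Since
we may start from a sequence of counterexamples, we are free to pass to subsequences.
Constants are positive and independent of $n$, and $a\ll b$ means that the constant $a$
is small enough in terms of $b$. The symbols $o$, $O$, $\Omega$ are uniform over all
vertices and forests involved. `Almost all' vertices means all but $o(n)$, and `whp'
means with probability $1-o(1)$. We often use that if $O(n)$ non-negative numbers have sum
$o(n^2)$, then all but $o(n)$ of them are $o(n)$.

\section{Derivation of the main theorems from the structural results}\label{sec:derive}

A \emph{sparse cut} is a partition $A,B$ of $V$ with $|A|,|B|=\Omega(n)$ and
$e(A,B)=o(n^2)$. A graph is \emph{well connected} if $e(S,S^c)=\Omega(|S||S^c|)$ for all
$S\subseteq V$. If $\delta(G)=\Omega(n)$, this bound is automatic for
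$|S|\le\delta(G)/2$. So, after passing to a subsequence, such a graph either has a sparse
cut or is well connected. Besides Theorem~\ref{nocut} we need three results.

\begin{lemma}\label{cliques}
Let $G$ be $D$-regular with a sparse cut. Suppose that $n\le2D+1$, or that $n=2D+2$ and
$D$ is odd. Then $G$ decomposes into at most one perfect matching and
$\lfloor D/2\rfloor$ $2$-factors. Each $2$-factor is a Hamilton cycle or, only if
$n=2D+2$, consists of two cycles of length $n/2$.
\end{lemma}

\begin{lemma}\label{cliquespack}
If $\delta(G)\ge n/2$ and $G$ has a sparse cut, then $G$ has $\lfloor n/7\rfloor$
edge-disjoint Hamilton cycles.
\end{lemma}

\begin{lemma}\label{connpack}
If $\delta:=\delta(G)\ge n/2$ and $G$ is well connected, then $G$ has $\reg(n,\delta)/2$
edge-disjoint Hamilton cycles.
\end{lemma}

\begin{proof}[Proof of Theorems~\ref{onefact} and~\ref{hamdec}]
In both theorems $n\le2D+1$, or else we are in Theorem~\ref{onefact} with $n=2D+2$
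divisible by $4$. An even cycle splits into two matchings, so Lemma~\ref{cliques} deals
with graphs that have a sparse cut. For well connected graphs we apply
Theorem~\ref{nocut}, after deleting a perfect matching if $D$ is odd.

To see that this matching exists, suppose otherwise. By Tutte's theorem some $G-S$ has at
least $|S|+2$ odd components. A component of order $b\le D$ sends at least
$b(D+1-b)\ge D$ edges to $S$, so there are at most $|S|$ of those. Hence two odd
components have order at least $D+1$, and so at least $D+2$. This contradicts
$n\le 2D+2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{packing}]
If $G$ has a sparse cut, then $\delta=n/2+o(n)$, because the smaller class contains a
vertex with $o(n)$ crossing edges. So $\reg(n,\delta)/2=n/8+o(n)$ by~\eqref{regest}, and
Lemma~\ref{cliquespack} applies. Otherwise use Lemma~\ref{connpack}.
\end{proof}

\section{Tools}\label{sec:tools}

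\subsection{Standard results}
We freely use the theorems of Hall, K\"onig, Vizing, Petersen and Dirac (see~\cite{West}),
and the concentration inequalities of Chernoff, Hoeffding and McDiarmid (see~\cite{JLR}).
A graph with a proper $t$-edge-colouring also has an \emph{equitable} one, in which the
sizes of the $t$ matchings differ by at most one.

We need the max-flow min-cut theorem in the following form. Take a bipartite graph with
classes $U,W$, a number $c>0$, and a function $f\ge0$ with $f(U)=f(W)$. The edges can be
given weights in $[0,c]$ with weighted degrees $f$ if and only if
\begin{equation}\label{flow}
c\,e(S,T)\ge f(S)+f(T)-f(U)\qquad\text{for all }S\subseteq U,\ T\subseteq W.
\end{equation}
If $c=1$ and $f$ is integral, this gives an $f$-factor.

The next fact is a weak form of a theorem of Alon~\cite{Alon}.

\begin{prop}\label{arb}
Every graph $G$ decomposes into at most $\Delta(G)/2+o(n)$ linear forests.
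\end{prop}
\begin{proof}
Fix an even $k$ and split $V$ randomly into $k$ parts. Whp each vertex has at most
$t=\Delta(G)/k+o(n)$ neighbours in each part. So the edges between any two parts split into
$t$ matchings, and the edges within the parts into $t+1$ matchings. By Walecki's
construction, $K_k$ decomposes into $k/2$ Hamilton paths. Taking one matching for each
edge of such a path gives a linear forest. This yields $(k/2+1)t+1$ forests in all. Now
let $k$ tend to infinity slowly.
\end{proof}

\subsection{Expanders}
Let $0<\nu\le1/3$, and let $U,W$ be non-empty vertex sets, not necessarily disjoint. We
call $(U,W)$ a \emph{$\nu$-expander} in $G$ if
\[
e_G(S,T)\ge\nu|S||T|\quad\text{for all }S\subseteq U,\ T\subseteq W\text{ with }
\frac{|S|}{|U|}+\frac{|T|}{|W|}\ge1-\nu .
\]
An \emph{expander} is a $\nu$-expander for some constant $\nu$. Note that each vertex of
$U$ has at least $\nu|W|$ neighbours in $W$, and vice versa.

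\begin{lemma}\label{basic}
Let $(U,W)$ be a $\nu$-expander and $m:=\min\{|U|,|W|\}$.
\begin{itemize}
\item[(i)] Deleting at most $\nu m/10$ vertices from each set, and at most $\nu m/10$
edges at each vertex, leaves a $\nu/2$-expander.
\item[(ii)] Any two vertices of $U\cup W$ are joined by a path of length at most $2/\nu$
that uses only edges between $U$ and $W$.
\item[(iii)] Suppose that $U,W$ are disjoint and of size $m$, that $q\le\nu m/3$, and that
$f$ takes integer values in $[(1-\nu)q,q]$ with $f(U)=f(W)$. Then $G[U,W]$ has an
$f$-factor.
\item[(iv)] Suppose that $m=\Omega(n)$, and keep each edge independently with a constant
probability $p$. Then whp $(U,W)$ is a $p\nu/10$-expander in the resulting graph.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Sets $S,T$ whose relative sizes in the new pair add up to at least $1-\nu/2$ have
relative sizes adding up to at least $1-\nu$ in the old pair. One of them has size at
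least $m/3$. So at most $3\nu|S||T|/10$ is subtracted from $e(S,T)$.

(ii) Let $\emptyset\ne S\subseteq U$, and apply the definition with
$T:=W\setminus N(S)$. Either $T$ is empty, or the relative size of $N(S)$ in $W$ exceeds
that of $S$ in $U$ by $\nu$. The same holds with $U$ and $W$ interchanged. Now iterate,
starting from one vertex.

(iii) We check~\eqref{flow}. If $|S|+|T|<(1-\nu)m$, then $f(S)+f(T)\le f(U)$. Otherwise we
may assume that $|T|\ge m/3$, and then $e(S,T)\ge q|S|\ge f(S)$.

(iv) Put $\mu:=p\nu/10$. If $S,T$ both have relative size at least $\mu$, then $e(S,T)$
drops below half its expectation with probability $e^{-\Omega(n^2)}$, so a union bound
applies. Whp each vertex of $U$ keeps at least $5\mu|W|$ neighbours in $W$. If
$|S|<\mu|U|$, then $T$ misses at most $2\mu|W|$ of them. The case of small $T$ is
symmetric.
\end{proof}

Random subsets of an expander form an expander. We prove this by the sampling argument of
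Goldreich, Goldwasser and Ron~\cite{GGR}; see DeBiasio~\cite{DeB} for a related result.

\begin{lemma}\label{inherit}
For each $\nu$ there is $\nu'>0$ with the following property. Every $\nu$-expander
$(U,W)$ has $n^{O(1)}$ `test sets' in $U$ and in $W$ such that $(U',W')$ is a
$\nu'$-expander whenever $\emptyset\ne U'\subseteq U$, $\emptyset\ne W'\subseteq W$,
\[
\left|\frac{|X\cap U'|}{|U'|}-\frac{|X|}{|U|}\right|\le\frac{\nu}{10}
\quad\text{for each test set $X$ in }U,
\]
and the same holds for $W'$ and the test sets in $W$.
\end{lemma}
\begin{proof}
Let $t:=\lceil120/\nu^3\rceil$ and $\nu':=\nu/(30t)$. For $z\in U^t$, let $T_z$ be the set
of vertices of $W$ adjacent to no entry of $z$, and let
$S_z:=\{u\in U:d(u,T_z)<\nu|T_z|\}$. The test sets are the $S_z$, the $T_z$, and the
neighbourhoods of vertices in $U$ and in $W$.

Suppose that $S\subseteq U'$ and $T\subseteq W'$ satisfy $e(S,T)<\nu'|S||T|$, and that
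$\sigma:=|S|/|U'|$ and $\tau:=|T|/|W'|$ satisfy $\sigma+\tau\ge1-\nu'$. Some vertex of $S$
has fewer than $\nu'|W'|$ neighbours in $T$, but at least $0.9\nu|W'|$ in $W'$. Hence
$\sigma\ge1-\tau-\nu'\ge\nu/2$. Likewise $\tau\ge\nu/2$.

Choose $z\in S^t$ uniformly at random and put $p_w:=d(w,S)/|S|$. Then
\[
\mathbb E|T\setminus T_z|\le t\nu'|T|,\qquad
\mathbb E\,e(S,T_z)=|S|\sum_{w\in W}p_w(1-p_w)^t\le|S||W|/t .
\]
Fix $z$ for which both quantities are at most three times these bounds. Then
$|T_z|/|W|\ge\tau-\nu/5\ge\nu/4$. So
$|S\setminus S_z|\le e(S,T_z)/(\nu|T_z|)\le\nu|S|/10$, and $|S_z|/|U|\ge\sigma-\nu/5>0$.
Thus the relative sizes of $S_z$ and $T_z$ add up to at least $1-\nu$, although
$e(S_z,T_z)<\nu|S_z||T_z|$. This is a contradiction.
\end{proof}

\subsection{Hamilton cycles in expanders}
A digraph on $N$ vertices is a \emph{robust $(\mu,\tau)$-outexpander} if for each set $S$
with $\tau N\le|S|\le(1-\tau)N$, at least $|S|+\mu N$ vertices have at least $\mu N$
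inneighbours in $S$. The following theorem is due to K\"uhn, Osthus and
Treglown~\cite{KOT}. Lo and Patel~\cite{LP} proved it without the regularity lemma.

\begin{thm}\label{KOT}
Let $1/N\ll\mu\le\tau\ll\eta$. Every robust $(\mu,\tau)$-outexpander on $N$ vertices whose
in- and outdegrees are all at least $\eta N$ has a directed Hamilton cycle.
\end{thm}

\begin{lemma}\label{extend}
Let $\gamma\ll\nu$. Let $F$ be a linear forest that is balanced with respect to a
partition $U,W$ of $V$, and let $Y:=\{v:d_F(v)<2\}$. Suppose that $|Y|=\Omega(n)$, that
$F$ has at most $\gamma|Y|$ non-trivial paths, and that $(Y\cap U,Y\cap W)$ is a
$\nu$-expander in a graph $R$. Then $F$ can be extended to a Hamilton cycle on $V$ by
crossing edges of $R$.
\end{lemma}
\begin{proof}
As $F$ is balanced, $|Y\cap U|$ and $|Y\cap W|$ differ by at most $2\gamma|Y|$. We may
assume that $F$ has an edge. By Lemma~\ref{basic}(i),(ii) we can join the non-trivial
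paths greedily into one path $P$, using $O(\gamma/\nu)|Y|$ isolated vertices. After adding
one more edge if necessary, $P$ has ends $u_1\in U$ and $w_1\in W$. The forest is still
balanced, so equally many vertices of $U$ and $W$ lie outside $P$. By
Lemma~\ref{basic}(i),(iii), $R$ has a perfect matching $u_2w_2,\dots,u_Nw_N$ on them, with
$u_k\in U$ and $w_k\in W$.

Form a digraph on $\{1,\dots,N\}$ with an edge $k\to\ell$ whenever $k\ne\ell$ and
$w_ku_\ell\in E(R)$. The $u_k$ and the $w_k$ form a $\nu/2$-expander, so all in- and
outdegrees are at least $\nu N/3$. Let $\tau\ll\nu$ and $\mu:=\nu\tau/4$. Given $S$ with
$|S|\ge\tau N$, let $T$ be the set of vertices with fewer than $\mu N$ inneighbours in
$S$. Then $T$ is empty or $|S|+|T|<(1-\nu/2)N$. So Theorem~\ref{KOT} gives a directed
Hamilton cycle. Replace its vertex $1$ by $P$, and every other vertex $k$ by $u_kw_k$.
\end{proof}

\subsection{The completion lemma}
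We now state the central lemma. Condition (C2) allows a few exceptional vertices, and (C4)
supplies the colours from which the absorber is made.

\begin{lemma}\label{complete}
Let $G$ be a graph with a vertex partition $U,W$, where $|U|,|W|=n/2+o(n)$. Let
$J_1,\dots,J_r$ be linear forests, each consisting of $o(n)$ fictive edges, such that
\begin{equation}\label{degrees}
d_G(v)=\sum_{i=1}^r(2-d_{J_i}(v))\qquad\text{for all }v\in V.
\end{equation}
Suppose that the following hold for some constant $\nu$.
\begin{itemize}
\item[(C1)] $(U,W)$ is a $\nu$-expander in $G$.
\item[(C2)] There are a number $d$ and a set $Z$ of $o(n)$ vertices, independent in $G$,
such that each $v\notin Z$ has $d+o(n)$ neighbours in the opposite class and lies in
$o(n)$ of the $J_i$.
\item[(C3)] Either $e_G(U),e_G(W)\ge\nu n^2$, or $e_G(U)=e_G(W)=0$ and all the $J_i$ are
balanced.
\item[(C4)] At least $\nu n$ of the $J_i$ are (possibly empty) matchings inside $U$.
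\end{itemize}
Then $E(G)$ has a partition $E_1,\dots,E_r$ such that each $J_i+E_i$ is a Hamilton cycle
on $V$.
\end{lemma}

\begin{cor}\label{nonbip}
Suppose that $(V,V)$ is an expander in $G$ and that all degrees are $d+o(n)$.
\begin{itemize}
\item[(i)] If $G$ is regular of even degree, then it has a Hamilton decomposition.
\item[(ii)] Let $2r\le d-\Omega(n)$. Let $J_1,\dots,J_r$ be linear forests of $o(n)$
fictive edges each, with every vertex lying in $o(n)$ of them. Then there are disjoint
sets $E_1,\dots,E_r\subseteq E(G)$ such that each $J_i+E_i$ is a Hamilton cycle.
\end{itemize}
\end{cor}
\begin{proof}
Split $V$ randomly into halves $U,W$. By Lemma~\ref{inherit}, whp $(U,W)$, $(U,U)$ and
$(W,W)$ are expanders, and whp each vertex has $d/2+o(n)$ neighbours in each half. So (i)
follows from Lemma~\ref{complete} with $Z$ and all the forests empty.

For (ii), let $h(v):=2r'-d_G(v)-\sum_id_{J_i}(v)$. We can choose an integer $r'=d/2+o(n)$
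such that $0<\max h\le2\min h$. Since $h(V)$ is even, some loopless multigraph has degrees
$h$. These degrees are $o(n)$, so it splits greedily into $o(n)$ matchings of size $o(n)$.
Add these matchings to the list of forests, followed by $\Omega(n)$ empty forests to make
$r'$ in all. Now~\eqref{degrees} holds and Lemma~\ref{complete} applies.
\end{proof}

\section{The two cliques case}\label{sec:cliques}

In this section $\delta(G)\ge n/2-1$ and $G$ has a sparse cut. Among the partitions of $V$
into two classes of size at least $n/3$, let $A,B$ have the fewest crossing edges. Put
$H:=G[A,B]$ and $h(v):=d_H(v)$. Then $e(H)=o(n^2)$, so $h(v)=o(n)$ for all $v$ outside a
set $Z$ of size $o(n)$. The minimum degree now gives $|A|,|B|=n/2+o(n)$, and each
$v\notin Z$ is adjacent to almost all of its own class. Moving a single vertex cannot
decrease the cut, so $h(v)\le d_G(v)/2$ for every $v$.

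An \emph{$AB$-path} of a linear forest is a component with one end in each class. The
number of $AB$-paths has the same parity as the number of crossing edges. Our aim in both
lemmas is to find linear forests with a positive even number of $AB$-paths, and then to
complete them inside $A$ and inside $B$.

\subsection{Proof of Lemma~\ref{cliques}}
Let $r:=\lfloor D/2\rfloor$, and note that $D=n/2+o(n)$.

\step{Step 1: Counting the crossing edges.}
If $v\in A$ has $\bar d(v)$ non-neighbours in $A\setminus\{v\}$, then
\begin{equation}\label{hv}
h(v)=D+1-|A|+\bar d(v),
\end{equation}
and similarly in $B$. Call the partition \emph{special} if $|A|=|B|=D+1$. In that case
$n=2D+2$, both classes have even size, and $h=\bar d$. So $e(H)$ is twice the number of
non-edges in either class, and $\Delta(H)\le e(H)/2$. If the partition is not special,
then the smaller class has size $b\le D$, and $e(H)\ge b(D+1-b)\ge D$. In both cases
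\begin{equation}\label{maxdeg}
\Delta(H)\le\min\{D,e(H)\}/2 .
\end{equation}

Call an inside edge $vw$ \emph{awkward} if $h(v)+h(w)>3e(H)/4$. Consider an edge $vw$ in
$A$, and recall that $h(v)+h(w)\le D$. It is not awkward in any of the following cases,
by~\eqref{hv}.
\begin{itemize}
\item If $|A|\le D$, the other vertices of $A$ send at least $|A|-2$ edges to $B$.
\item If $|A|=D+1$, the $h(v)+h(w)$ non-edges at $v$ and $w$ inside $A$ end in
$A\setminus\{v,w\}$. So this set sends at least $h(v)+h(w)$ edges to $B$.
\item If $|B|\le D-1$, then $e(H)\ge2|B|$.
\end{itemize}
So an awkward edge can only occur inside a class of size $D+2$, when $n=2D+2$ and $D$ is
odd. There is at most one, since by~\eqref{maxdeg} two of them would meet more than
$3e(H)/2-e(H)/2$ edges of $H$.

\step{Step 2: Removing a perfect matching.}
If $D$ is odd, we construct a perfect matching $M$. Start with the awkward edge $vw$, if
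there is one. If $|A|$ is odd, add a crossing edge disjoint from it. This is possible
because the partition is then not special, so that $e(H)\ge D>2r\ge h(v)+h(w)$. Match the
remaining vertices of $Z$ greedily within their classes, and finish inside each class by
Dirac's theorem. Delete $M$ from $G$ and $H$.

Now $G$ is $2r$-regular, so $e(H)$ is even. Put $t:=\min\{r,e(H)/2\}$. Then
$\Delta(H)\le t$, and $t=r$ unless the partition is special. Moreover, for each inside
edge $vw$, at least $e(H)/4-1$ edges of $H$ avoid both $v$ and $w$.

\step{Step 3: Choosing the linear forests.}
We decompose $H\cup G[Z]$ into linear forests $J_1,\dots,J_r$ with $o(n)$ edges each, such
that the following hold.
\begin{itemize}
\item[(J1)] Each $J_i$ has a positive even number of $AB$-paths, except that $J_i$ may
have no crossing edges if the partition is special.
\item[(J2)] At least $r/11$ of the $J_i$ are (possibly empty) matchings of at most $100$
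crossing edges.
\end{itemize}
By K\"onig's theorem, $H$ has an equitable decomposition into $t$ matchings, each of size
at least two.

\smallskip\noindent\emph{Case 1: $e(H)\le100r$.}
Here we may take $Z:=\{v:h(v)\ge n^{2/3}\}$, so that $G[Z]$ has $O(n^{2/3})$ edges. The
matchings have size at most $100$. Add $r-t$ empty matchings, and pair up those of odd
size. For each inside edge $vw$ of $G[Z]$, at least $r/200-1$ matchings are empty or have
an edge avoiding $v$ and $w$. Choose one of them, add $vw$ to it, and mark the avoiding
edge. We can do this so that no two chosen matchings coincide or are paired.

Now in each pair, move one unmarked crossing edge from one member to the other. If the
pair has a chosen member, that member gives up the edge. Each resulting graph is a
matching plus at most one edge, so it is a linear forest. It has an even number of
crossing edges. If it has any, then one of them is a component: a marked edge is one, and
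a matching that receives an edge had at least three edges before. This gives (J1), and
(J2) holds for at least $r/2-o(n)$ indices.

\smallskip\noindent\emph{Case 2: $e(H)>100r$.}
Now $t=r$ and the matchings have size at least $100$. Let $J_i$ initially consist of two
edges of the $i$th matching. Choose these in turn, avoiding the at most $40$ vertices that
already lie in $r/10$ or more of the $J_i$.

Split the other edges of $H\cup G[Z]$ into \emph{items} as follows. First take a maximal
edge-disjoint family of \emph{cherries}, that is, paths of two crossing edges with middle
vertex in $Z$ and ends outside $Z$. The remaining crossing edges are even in number and
form a graph of maximum degree $o(n)$. Pair them up arbitrarily to form items. Each inside
edge of $G[Z]$ is an item by itself. There are at most $\eps n^2$ items, where
$\eps=o(1)$.

Add the items one at a time, the cherries last. Each goes to some $J_i$ with $i\le0.9r$
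that is vertex-disjoint from it and has fewer than $\sqrt\eps n$ items so far. At most
$4r/10+o(n)$ indices are excluded for an item that is not a cherry, and at most
$r/10+r/2+o(n)$ for a cherry. So this is possible. The two initial edges of each $J_i$
remain components, which gives (J1). The indices $i>0.9r$ give (J2).

\step{Step 4: Completing the forests.}
Suppose first that $J_i$ has crossing edges. Add a matching of temporary edges inside $B$,
as follows. Append all non-trivial paths with both ends in $B$, one after another, to one
$AB$-path, and then pair up the ends in $B$ of the $AB$-paths. In the resulting linear
forest all non-trivial paths end in $A$. Suppress its vertices in $B$, that is, replace
each excursion into $B$ by a fictive edge. This gives a linear forest $J_i^A$ on $A$ with
the same degrees on $A$ as $J_i$. If $J_i$ has no crossing edges, let $J_i^A:=J_i[A]$.

We apply Lemma~\ref{complete} to these forests and the graph $G_A$ obtained from $G[A]$ by
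deleting the edges inside $Z$. Clearly~\eqref{degrees} holds, and each vertex outside $Z$
lies in $o(n)$ forests. Since $\delta(G_A)\ge n/4-o(n)$, there are halves $U,W$ of $A$ in
each of which every vertex of $A$ has at least $n/8-o(n)$ neighbours. Exchange at most
$n/100$ vertices of $W$ for vertices of $U$ so that $J_i^A$ is a matching inside $U$ for
$\lfloor n/10^4\rfloor$ of the indices in (J2). Every vertex still has at least $n/10$
neighbours in the opposite half, and $G_A$ has $o(n^2)$ non-edges. Hence $(U,W)$ is a
$1/10$-expander: use the degrees if $S$ or $T$ has relative size below $1/10$, and the
number of non-edges otherwise. So (C1)--(C4) hold, and we obtain a partition
$E_1,\dots,E_r$ of $E(G_A)$.

If $J_i$ has crossing edges, then $J_i+E_i$ and the temporary edges form one cycle through
all of $A$. So $J_i+E_i$ is a linear forest in which every vertex of $A$ has degree two.
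Suppress the vertices of $A$ to obtain a linear forest $J_i^B$ on $B$, with the same
degrees on $B$ as $J_i$. If $J_i$ has no crossing edges, let $J_i^B:=J_i[B]$. The same
application of Lemma~\ref{complete}, now in $B$, gives sets $E_1',\dots,E_r'$. The graphs
$J_i+E_i+E_i'$ decompose $G$. Each is a Hamilton cycle, unless $J_i$ has no crossing
edges, in which case it consists of a cycle on $A$ and a cycle on $B$. \qed

\subsection{Proof of Lemma~\ref{cliquespack}}
Let $r:=\lfloor n/7\rfloor$ and assume that $|A|\le|B|$. If $|A|=|B|$, then $h(v)\ge1$ for
all $v$. Otherwise $h(v)\ge2$ for all $v\in A$. Either way, for each vertex at least
$|A|-1$ edges of $H$ avoid it. So deleting fewer than $2r$ edges from $H$ never leaves a
star, and we can greedily choose edge-disjoint matchings $J_1,\dots,J_r$ of size two in
$H$.

For each $v\in Z$ in turn, we raise its degree to two in every $J_i$, using unused edges
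from $v$ to vertices outside $Z\cup V(J_i)$. First, in each $J_i$ that already contains
$v$, add an inside edge; $v$ has at least $n/4$ of these. In every other $J_i$ add two
edges going to the same class. This is possible as $v$ always has at least $n/2-2r-o(n)$
unused edges.

Each $J_i$ now has exactly two $AB$-paths, and its set of inner vertices is $Z$. Define a
fictive matching $J_i^A$ on $A\setminus Z$ by joining the ends of each non-trivial path
with both ends in $A$, and joining the ends in $A$ of the two $AB$-paths. Define $J_i^B$
likewise. Each $v\notin Z$ lies in at most $h(v)+|Z|=o(n)$ of these matchings. Apply
Corollary~\ref{nonbip}(ii) to the almost complete graphs $G[A\setminus Z]$ and
$G[B\setminus Z]$. For each $i$, the two edge sets obtained extend $J_i$ to a Hamilton
cycle of $G$. \qed

\section{The well connected case}\label{sec:connected}

\subsection{Proof of Theorem~\ref{nocut}}\label{sec:nocut}
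Let $G$ be $2r$-regular and well connected, so that $r=\Omega(n)$. By
Corollary~\ref{nonbip}(i) we may assume that $(V,V)$ is not an expander.

\step{Step 1: Finding a bipartition.}
We first show that $G$ is nearly bipartite, by an argument as in~\cite{KLOS}. There are
non-empty sets $S,T$ with $|S|+|T|\ge n-o(n)$ and $e(S,T)=o(|S||T|)$. Some vertex of $S$
has $o(n)$ neighbours in $T$, so $|S|\ge|T^c|-o(n)=\Omega(n)$. Likewise $|T|=\Omega(n)$.
By regularity,
\[
e(S^c,T^c)=e(S,T)+2r(n-|S|-|T|)=o(n^2).
\]
Each edge leaving $S\setminus T$ is counted in $e(S,T)$ or in $e(S^c,T^c)$. As $G$ has no
sparse cut, $|S\setminus T|=o(n)$. Similarly $|T\setminus S|=o(n)$. Hence
$e(S)+e(S^c)=o(n^2)$.

Let $U,W$ be a maximum cut, with $k:=|U|-|W|\ge0$. There are $o(n^2)$ inside edges, and at
most $r$ at any vertex. Counting degrees gives $e(U)-e(W)=kr$, so $k=o(n)$. Let $Z$ be a
set of $o(n)$ vertices such that every other vertex has $o(n)$ inside edges.

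We claim that $(U,W)$ is an expander. If not, there are non-empty $S\subseteq U$ and
$T\subseteq W$ with $|S|+|T|\ge n/2-o(n)$ and $e(S,T)=o(|S||T|)$. Every vertex has at
least $r$ crossing edges, so $|S|,|T|=\Omega(n)$ as before. Moreover,
\[
e(U\setminus S,W\setminus T)\le2r(|W|-|T|)-2r|S|+e(S,T)+o(n^2)\le o(n^2).
\]
So $S\cup(W\setminus T)$ and its complement form a sparse cut, a contradiction.

\step{Step 2: Choosing the linear forests.}
By Vizing's theorem, $G[U]$ has an equitable decomposition into $r+1$ matchings. Since
$e(U)\ge k(r+1)-k$, at most $k$ of them have fewer than $k$ edges. So for
$r_0:=\lfloor r/10\rfloor$ we can choose edge-disjoint matchings $J_1,\dots,J_{r_0}$ of
size exactly $k$ inside $U$.

Consider the graph of the remaining inside edges. Split each $z\in Z$ into two vertices of
degree at most $r/2+1$, the first of which receives all edges from $z$ to $Z$. By Vizing's
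theorem, the parts of this graph on $U$ and on $W$ each decompose equitably into $r-r_0$
matchings. When the splitting is undone, these become linear forests. Indeed, in each of
them the vertices outside $Z$ have degree at most one, and the edges inside $Z$ form a
matching. The part on $U$ has $k(r-r_0)$ more edges than the part on $W$. So pairing the
forests in order of size gives balanced linear forests $J_{r_0+1},\dots,J_r$, with $o(n)$
edges each.

Finally, split $G[Z\cap U,Z\cap W]$ into at most $|Z|$ matchings, and add them to distinct
$J_i$ with $i\le r_0$. These remain balanced linear forests. Now Lemma~\ref{complete}
applies to the $J_i$ and the rest of $G$, with $d=2r$ and the second alternative in (C3).
It gives a Hamilton decomposition of $G$. \qed

\subsection{Proof of Lemma~\ref{connpack}}
Let $D:=\reg(n,\delta)$. As in~\cite{KLO}, either $G$ has room for a factor of degree well
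above $D$, or it contains an almost complete spanning bipartite graph. In the second case
we randomize a $D$-factor on that bipartite graph, as is done in~\cite{KLO,CKK}. We start
with this step.

\begin{lemma}\label{mix}
Let $F$ be a $D$-factor of $G$ with $D\ge n/5$. Suppose that $P,P^c$ is a partition for
which $o(n^2)$ crossing pairs are non-edges of $G$, and almost all vertices have at least
$n/20$ crossing edges in $F$. Then $G$ has a well connected $D$-factor.
\end{lemma}
\begin{proof}
Let $E$ be the set of crossing edges of $F$, so that $|E|\ge n^2/50$. Let $\gamma\ll1$;
all implied constants below are independent of $\gamma$. Take
$N:=\lfloor\gamma n^2\rfloor$ independent uniform samples $(pq,p'q')$ from $E\times E$,
where $p,p'\in P$. A sample \emph{involves} the pairs $pq,p'q',pq',p'q$. Call it
\emph{active} if $pq',p'q\in E(G)\setminus E(F)$ and no other sample involves any of its
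four pairs. For each active sample, replace $pq,p'q'$ by $pq',p'q$. The result is a
$D$-factor $F'$.

It suffices to consider cuts $S,S^c$ with both sides of size at least $D/2$. If
$e_F(S,S^c)\ge3\gamma n^2$, then $e_{F'}(S,S^c)\ge\gamma n^2$. Otherwise each side
contains $\Omega(n^2)$ edges of $E$. This gives $\Omega(n^4)$ possible samples with
$pq\subseteq S$ and $p'q'\subseteq S^c$. All but $O(\gamma n^4)$ of them satisfy
$pq',p'q\in E(G)\setminus E(F)$. A given pair is involved in a random sample with
probability $O(1/n^2)$, so a given sample clashes with another one with probability
$O(\gamma)$. Hence the expected number of active samples with $pq\subseteq S$ and
$p'q'\subseteq S^c$ is $\Omega(N)$. Changing one sample changes this number by $O(1)$. By
McDiarmid's inequality and a union bound over $S$, whp it is $\Omega(N)$ for all these
cuts. Each such sample adds two edges between $S$ and $S^c$.
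\end{proof}

We may assume that $\delta/n\to(1+\theta^2)/2$, where $0\le\theta\le1$.
By~\eqref{regest}, $D/n\to g:=(1+\theta)^2/4$. Let $F$ be a $D$-factor of $G$. If
$\theta>1/2$, then $g>1/2$, so $F$ is well connected and Theorem~\ref{nocut} applies. So
let $\theta\le1/2$.

\step{Case 1:} \emph{There is a constant $\eta<1/2$ such that
$e_G(P,Q)\ge D(|P|+|Q|-n)+\eta n|P|$ whenever $|P|\le|Q|$ and $|P|+|Q|\ge(1-\eta)n$.}

Then $(V,V)$ is an $\eta/8$-expander in $G$: use this inequality if $|P|\ge n/4$, and the
minimum degree otherwise. Let $\rho:=\eta/10$. For all $P,Q$ with $|P|\le|Q|$ we have
\[
(D+\rho n)(|P|+|Q|-n)+\rho\,e_G(P^c,Q^c)\le D(|P|+|Q|-n)+\rho n|P|\le e_G(P,Q).
\]
(The middle term is negative if $|P|+|Q|<(1-\eta)n$.) This is exactly~\eqref{flow} for the
bipartite double cover of $G$, with $c=1-\rho$ and $f(v)=D+\rho n-\rho d_G(v)$. Add $\rho$
to the resulting weights, and average over the two copies of each edge. We obtain weights
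in $[\rho,1]$ on $E(G)$ with all weighted degrees equal to $D+\rho n$. Keep each edge
independently with probability equal to its weight. Whp all degrees are $D+\rho n+o(n)$,
and $(V,V)$ is an expander by Lemma~\ref{basic}(iv). Corollary~\ref{nonbip}(ii), with
empty forests, gives $D/2$ edge-disjoint Hamilton cycles.

\step{Case 2:} \emph{There are $P,Q$ with $0<|P|\le|Q|$, $|P|+|Q|\ge n-o(n)$ and
$e_G(P,Q)\le D(|P|+|Q|-n)+o(n|P|)$.}

We may assume that $|P|/n\to x$ and $|Q^c|/n\to y$, so that $y\le x\le1-y$. Each vertex of
$P$ has at least $\delta-|Q^c|$ neighbours in $Q$. If $x=0$, this gives
$\delta\le D+o(n)$, which is false as $\theta\le1/2$. So $x>0$ and
\begin{equation}\label{tight}
\frac{1+\theta^2}{2}-y\le g\Big(1-\frac yx\Big)\le g\Big(1-\frac y{1-y}\Big).
\end{equation}
The inequality between the outer terms rearranges to $(1-2y-\theta)^2\le0$. Hence
$y=(1-\theta)/2$, equality holds throughout~\eqref{tight}, and $x=(1+\theta)/2$. It
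follows that almost all $v\in P$ satisfy $d_G(v,Q)=\delta-yn+o(n)$. These vertices have
degree $\delta+o(n)$ and are adjacent to almost all of $Q^c$.

We claim that $|P\setminus Q|=o(n)$. Almost all vertices of $Q^c$ have degree at least
$xn-o(n)$. If $\theta>0$, this exceeds $\delta$ by $\Omega(n)$, and the claim follows. If
$\theta=0$, then $e_G(P,Q)=o(n^2)$. So all but $o(n^2)$ of the pairs between $P\cap Q$ and
$P\setminus Q$ are non-edges, while all but $o(n^2)$ of them are edges. Thus one of these
two sets has size $o(n)$. It is not $P\cap Q$, since then $P,P^c$ would be a sparse cut.
This proves the claim.

So $P$ and $Q$ differ in $o(n)$ vertices, and $G[P,P^c]$ misses $o(n^2)$ pairs. Since
\[
e_F(P^c,Q^c)=e_F(P,Q)-D(|P|+|Q|-n)\le o(n^2),
\]
almost all vertices of $P^c$ have $D-o(n)$ crossing edges in $F$. Almost all $v\in P$ have
at least $D-d_G(v,P)=gyn/x+o(n)\ge n/13$ crossing edges in $F$. Now Lemma~\ref{mix} and
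Theorem~\ref{nocut} finish the proof. \qed

\section{Proof of the completion lemma}\label{sec:complete}

\subsection{Switches}
Let $F_1,F_2$ be edge-disjoint multigraphs. A \emph{switch} for them is a copy of
$K_{2,4}$, with classes $\{x,y\}$ and $\{v_1,v_2,v_3,v_4\}$, such that $F_1$ contains the
paths $v_1xv_2$ and $v_3yv_4$, while $F_2$ contains $v_3xv_4$ and $v_1yv_2$.

\begin{lemma}\label{switch}
Suppose that $F_1,F_2$ are $2$-regular. The eight edges of a switch can be redistributed
between them so that, in each of $F_1$ and $F_2$, the cycle or cycles through $x$ and $y$
become a single cycle on the same vertices. All other cycles are unchanged.
\end{lemma}
\begin{proof}
Deleting $x$ and $y$ from $F_j$ leaves some cycles and two paths. The ends of the two
paths form a partition $\pi_j$ of $\{v_1,v_2,v_3,v_4\}$ into two pairs. There are three
such partitions, so we can choose one, $\{a,a'\},\{b,b'\}$ say, that differs from $\pi_1$
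and $\pi_2$. Put $axa'$ and $byb'$ into $F_1$, and put $bxb'$ and $aya'$ into $F_2$. In
each $F_j$, the two paths are now joined once through $x$ and once through $y$.
\end{proof}

\subsection{Sketch of the proof}
We think of $1,\dots,r$ as colours. A few of them are \emph{absorbing}. Each absorbing
colour has a small \emph{window} $X\subseteq V$, and is extended at the start to a linear
forest that lacks only a perfect matching between $X\cap U$ and $X\cap W$. The switches in
this forest will ensure that any such matching is acceptable.

The other colours are completed to Hamilton cycles that cover all remaining edges outside
a reserved bipartite graph. It is then enough to split what is left into regular bipartite
graphs, one on each window. There are boundedly many windows, and they all contain a
common set, the \emph{hub}. So we can get the degrees right outside the hub by
distributing the edges to the hub, and then correct the degrees in the hub by a flow.

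\subsection{Proof of Lemma~\ref{complete}}
We colour the edges of $G$ gradually. We always write $J_i$ for the current class of
colour $i$, including its fictive edges. By~\eqref{degrees}, at all times
\begin{equation}\label{inv}
\text{the number of uncoloured edges at $v$ is }\sum_i(2-d_{J_i}(v)).
\end{equation}
Note that $r\le n$ and $\nu n/3\le d\le n$. Choose constants with $K\in\mathbb N$ and
\[
\zeta\ll\beta\ll\rho\ll1/K\ll\alpha\ll\nu'\ll\nu .
\]

\step{Step 1: Choosing the windows and the reserved edges.}
Let $m:=\lfloor\alpha n\rfloor$. Enlarge $Z$ to a set $Z'$ of size $o(n)$ such that
$U':=U\setminus Z'$ and $W':=W\setminus Z'$ have the same size, congruent to $m$ modulo
$K$. Put $V':=U'\cup W'$. Partition $U'$ randomly into a set $U_0$ of size $m$ and sets
$U_1,\dots,U_K$ of equal size. Partition $W'$ into $W_0,\dots,W_K$ in the same way. The
hub is $U_0\cup W_0$. Let $R$ contain each edge of $G[U',W']$ independently with
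probability $\rho$. By Lemmas~\ref{basic} and~\ref{inherit} and Chernoff's bound, we can
fix an outcome with the following properties.
\begin{itemize}
\item[(R1)] $(U_0,W_0)$ is a $\nu'$-expander in $G$, and $(U',W')$ is a $\rho^2$-expander
in $R$.
\item[(R2)] For each $v\in V'$ and each part $T$ of the opposite class,
$d_G(v,T)=2d|T|/n+o(n)$ and $d_R(v,T)=\rho\,d_G(v,T)+o(n)$.
\end{itemize}
The edges of $R\cup G[U_0,W_0]$ are \emph{reserved}. Choose even integers $q,q_0$ with
\[
Kq=\rho d-2\beta n+o(n),\qquad K^2q+q_0=Kq+2\alpha(1-\rho)d+o(n).
\]
Then $q,q_0=\Omega(n)$ and $K^2q+q_0\le2\alpha n$. Also
$(1-2\alpha)\rho d/K+o(n)\le(1-\alpha)q$, so (R2) implies the following.
\begin{itemize}
\item[(R3)] Each vertex has at most $(1-\alpha)q$ neighbours in $R$ in each of the sets
$U_1,\dots,U_K$, $W_1,\dots,W_K$.
\end{itemize}

The windows are the sets $X_{ab}:=U_0\cup W_0\cup U_a\cup W_b$ with $1\le a,b\le K$,
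together with the hub $X_{00}$. Each has size at most $3\alpha n$ and meets $U$ and $W$
equally. Among the colours in (C4), assign $q$ to each $X_{ab}$ and $q_0$ to $X_{00}$,
using each colour at most once. These are the absorbing colours. The other colours are
\emph{ordinary}, and $s$ denotes their number.

Let $p(v)$ be the number of absorbing colours whose window contains $v$. So
$p(v)=K^2q+q_0$ on the hub, and $p(v)=Kq$ on the rest of $V'$. By (R2),
\begin{equation}\label{res}
\text{each $v\in V'$ is incident with $p(v)+2\beta n+o(n)$ reserved edges.}
\end{equation}

Twice below we shall \emph{balance} some colours, at a time when each of them has $o(n)$
edges and only $o(n^2)$ inside edges have been coloured. In the second alternative of (C3)
there is nothing to do. In the first, we make $J_i$ balanced by adding a matching of
$o(n)$ uncoloured inside edges, which avoids $V(J_i)\cup Z'$ and the window of $i$, if it
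has one. In total at most $\eps n^2$ edges are used in this way, where $\eps=o(1)$. We
also avoid the $o(n)$ vertices that already meet $\sqrt\eps n$ of them, so each vertex
meets $o(n)$ of them in the end. As $e_G(U),e_G(W)\ge\nu n^2$, these choices can be made
greedily.

\step{Step 2: Preparing the absorbing colours.}
Balance the absorbing colours. Then pair up those with the same window, and treat the
pairs one after another. Let $\Gamma$ denote the current graph of crossing edges that are
neither coloured nor reserved. It arises from $G[U,W]$ by deleting at most $6\alpha n$
edges at each vertex. By Lemma~\ref{basic}(i), $(U,W)$ is a $\nu/2$-expander in $\Gamma$
even after any $O(\alpha/\nu)n$ vertices are deleted. This allows all the choices in this
step.

Consider a pair $i,i'$ with window $X$. Every dense graph contains $K_{2,4}$. So for each
$w\in X\cap W$ we can choose a copy of $K_{2,4}$ in $\Gamma$, with smaller class
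$\{x_w,y_w\}$, such that the copies are disjoint from each other and from
$X\cup V(J_i)\cup V(J_{i'})$. Colour each copy so that it is a switch for $J_i$ and
$J_{i'}$. Order $X\cap W$ cyclically, and let $w^+$ be the successor of $w$.

Let $j\in\{i,i'\}$. For each $w\in X\cap W$, join $w$ to one end of the two-edge path of
$J_j$ through $x_w$. Join the other end of that path to an end of the two-edge path
through $y_{w^+}$. For this we use paths of length $O(1/\nu)$ in $\Gamma$, given by
Lemma~\ref{basic}(ii), whose inner vertices avoid $X$ and all vertices already lying in
$J_j$. We give them colour $j$. Then
\begin{equation}\label{linked}
\text{for each $w\in X\cap W$, $J_j$ contains a path from $w$ through $x_w$ and $y_{w^+}$.}
\end{equation}

At this point each $w\in X\cap W$ is an end of a component of $J_j$ whose other end is
outside $X$. By (C4), each vertex of $X\cap U$ has degree at most one in $J_j$. Let $N$ be
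any fictive perfect matching between $X\cap U$ and $X\cap W$. A cycle in $J_j+N$ would use
an edge of $N$, and hence a vertex $w\in X\cap W$, whose path leads to a vertex of degree
one. So $J_j+N$ is a linear forest. It is balanced and has $O(\alpha/\nu)n$ edges. Use
Lemma~\ref{extend} to extend it to a Hamilton cycle by edges of $\Gamma$, give these edges
colour $j$, and discard $N$.

After this step, each absorbing $J_j$ is a balanced linear forest
satisfying~\eqref{linked}. It has degree one on its window and degree two everywhere else.

\step{Step 3: Covering the exceptional vertices.}
We treat the vertices $v\in Z'$ in turn, those of $Z$ first. Each $v$ has at least
$\nu n/4$ uncoloured edges $vw$, and none of them is reserved. For all of these edges
$w\notin Z$, since $Z$ is independent and is treated first. So $w$ lies in $o(n)$ ordinary
$J_i$, as each earlier vertex of $Z'$ has added at most one to this number.

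Form a bipartite graph between these vertices $w$ and a list containing $2-d_{J_i}(v)$
copies of each ordinary colour $i$. Join $w$ to the copies of $i$ if $w\notin V(J_i)$. The
two sides have equal size by~\eqref{inv}, and each vertex misses $o(n)$ vertices of the
other side. So Hall's theorem gives a perfect matching. Colour each edge $vw$ with the
colour matched to $w$. The $J_i$ remain linear forests.

Then balance the ordinary colours. Each ordinary $J_i$ is now a balanced linear forest
with $o(n)$ edges, in which all vertices of $Z'$ have degree two. Each vertex of $V'$ lies
in $o(n)$ of them.

\step{Step 4: The approximate decomposition.}
Let $G_1$ be the graph on $V'$ formed by the edges that are neither coloured nor reserved.
By~\eqref{inv} and~\eqref{res}, all its degrees are $2s-2\beta n+o(n)$. Only $o(n)$ inside
edges at any vertex of $V'$ have been coloured, so each vertex has $2r-d+o(n)$ inside
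edges in $G_1$. Thus the inside edges and the crossing edges of $G_1$ each form a graph
that is regular up to $o(n)$. Apply Proposition~\ref{arb} to these two graphs separately.
We obtain $s-\beta n+o(n)$ linear forests on $V'$, and each vertex has degree two in all
but $o(n)$ of them. After discarding $o(n)$ forests, we may assume that each has $n-o(n)$
edges.

We treat the remaining forests $F$ in rounds. Choose a colour $i$ uniformly from the at
least $\beta n/2$ ordinary colours not chosen before. Divide the paths of $F$, including
the trivial ones, into $o(n)$ vertex-disjoint segments of at most $\sqrt n$ vertices each,
covering $V'$. Select each segment independently with probability $\zeta$, and let $L$ be
the set of vertices in the selected segments. By Hoeffding's inequality, any given set
$T\subseteq V'$ satisfies
\begin{equation}\label{sample}
|L\cap T|=\zeta|T|+o(n)
\end{equation}
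with probability $1-\exp(-n^{\Omega(1)})$. We require this for $U'$, for $W'$, and for the
test sets that Lemma~\ref{inherit} provides for the uncoloured part of $R$.

Let $F'$ consist of $J_i$ and all edges of $F$ that avoid $L\cup V(J_i)$. This is a linear
forest. If $F$ consists of crossing edges, then $F'$ is balanced. If $F$ consists of
inside edges, then $F'$ has $(1-\zeta)n/2+o(n)$ edges in each class, while
$F[L\setminus V(J_i)]$ has $\zeta n/2+o(n)$ edges in each class. In this case we make $F'$
balanced by putting back $o(n)$ of the latter edges.

In both cases $F'$ has $o(n)$ non-trivial paths, and the set $Y\subseteq V'$ of its
vertices of degree less than two differs from $L$ in $o(n)$ vertices. Suppose that at most
$9\zeta n$ edges of $R$ have been coloured at each vertex. Then $(U',W')$ is a
$\rho^2/2$-expander in the uncoloured part of $R$. By~\eqref{sample} and
Lemma~\ref{inherit}, $(Y\cap U,Y\cap W)$ is an expander in it too, with a constant
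depending only on $\rho$. So Lemma~\ref{extend} extends $F'$ to a Hamilton cycle by
uncoloured edges of $R$. We give this cycle colour $i$. If the bound $9\zeta n$
or~\eqref{sample} fails, we stop the process.

Say that a round \emph{affects} $v\in V'$ if $v$ or one of its neighbours in $F$ belongs
to $L\cup V(J_i)$. Given the earlier rounds, this has probability at most $3\zeta+o(1)$,
since each vertex lies in $o(n)$ of the $J_i$ not yet chosen. By comparison with a
binomial distribution, whp no vertex is affected more than $4\zeta n$ times. If $v$ is not
affected and $d_F(v)=2$, then both its edges in $F$ are coloured in this round, and none
of its edges in $R$. So at most $8\zeta n+o(n)$ edges of $R$ are ever coloured at $v$, and
whp the process never stops. Likewise, the graph $H$ of uncoloured edges of $G_1$ whp
satisfies $\Delta(H)\le9\zeta n$. Fix such an outcome.

\step{Step 5: Covering the leftover.}
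There are $\beta n+o(n)$ ordinary colours left. Every colour class is balanced or is a
Hamilton cycle. So by~\eqref{inv}, the uncoloured graph has the same degree sum on $U$ as
on $W$, and hence equally many edges inside $U$ and $W$. All these inside edges belong to
$H$. We can therefore split $H$ into items, each of which is a crossing edge or a pair
consisting of an edge in $U$ and an edge in $W$.

Give the items in turn to the remaining ordinary colours. Each goes to some $J_i$ that is
vertex-disjoint from it and has fewer than $\sqrt\zeta n$ items so far. At most
$36\zeta n+9\sqrt\zeta n+o(n)<\beta n/2$ colours are excluded, so this is possible. Each
of these $J_i$ is still a balanced linear forest, and has at most $3\sqrt\zeta n$ edges.
Extend them one at a time to Hamilton cycles, applying Lemma~\ref{extend} to the
uncoloured part of $R$. We can do so by (R1) and Lemma~\ref{basic}(i), because at most
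$3\beta n$ edges of $R$ are coloured at any vertex throughout.

\step{Step 6: Splitting the reserved edges among the windows.}
All ordinary colours are now complete. So the graph $G_2$ of uncoloured edges consists of
reserved edges, and has degrees $p(v)$ by~\eqref{inv}. We decompose $G_2$ into a
$q$-regular graph $B_{ab}$ on each $X_{ab}$ with $a,b\ge1$, and a $q_0$-regular graph
$B_{00}$ on the hub.

First put $G_2[U_a,W_b]$ into $B_{ab}$, for all $a,b\ge1$. Consider $v\in U_a$ with
$a\ge1$. By (R3), the $K$ numbers $q-d_{G_2}(v,W_b)$ with $b\ge1$ lie in $[\alpha q,q]$.
As $p(v)=Kq$, they add up to $d_{G_2}(v,W_0)$. Distribute the edges from $v$ to $W_0$
uniformly at random among $B_{a1},\dots,B_{aK}$, subject to $v$ getting degree $q$ in
each. Then a given edge goes to a given $B_{ab}$ with probability at most $1/(\alpha K)$.
Do this independently for every such $v$, and symmetrically for the vertices of
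$W_1,\dots,W_K$. By (R3) and Chernoff's bound, whp each vertex of the hub has degree at
most $2q/(\alpha K)\le\nu'q/2$ in each $B_{ab}$. Fix such an outcome.

For each $(a,b)$ in turn, let $f(v):=q-d_{B_{ab}}(v)$ for $v$ in the hub. The window
$X_{ab}$ meets $U$ and $W$ equally, and its other vertices have degree $q$ in $B_{ab}$.
Hence $f(U_0)=f(W_0)$. At most $3\beta n+K^2q\le\nu'm/10$ edges of $G[U_0,W_0]$ at any
vertex have been coloured or assigned. So $(U_0,W_0)$ is a $\nu'/2$-expander in the graph
of the other edges. By Lemma~\ref{basic}(iii) this graph has an $f$-factor, which we add
to $B_{ab}$. This makes $B_{ab}$ $q$-regular. At the end, the unassigned edges form a
$q_0$-regular graph $B_{00}$ on the hub.

By K\"onig's theorem, each of these regular bipartite graphs decomposes into perfect
matchings of its window. Give one matching to each colour assigned to that window. Now all
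edges are coloured, and every absorbing colour class is $2$-regular.

\step{Step 7: Merging the cycles.}
Consider a pair $i,i'$ from Step~2, with window $X$. Each cycle of $J_i$ or $J_{i'}$ uses
an edge of the matching just added, since before that these graphs were forests. So it
contains some $w\in X\cap W$. By~\eqref{linked}, it also contains $x_w$ and $y_{w^+}$.

Apply Lemma~\ref{switch} to the switches of this pair, one after another. They are
disjoint, so none is disturbed by an earlier application, and no cycle is ever split.
Afterwards, in both colours, $x_w$ lies on the same cycle as $y_w$ and as $y_{w^+}$, for
every $w$. Hence all the $x_w$ lie on one cycle. Since every cycle contains some $x_w$,
both $J_i$ and $J_{i'}$ are Hamilton cycles. No fictive edge has changed its colour. Doing
this for every pair completes the proof. \qed

\end{document}
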